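\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Contours of the Brownian sheet and additive Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level sets of the Brownian sheet and of additive Brownian motion have Hausdorff dimension $3/2$. We study their nontrivial connected components, called contours. We prove that, at any fixed level, almost surely every contour of additive Brownian motion has Hausdorff dimension $(1+\sqrt{17})/4=1.2807\ldots$. This is the value predicted by Pete's work on corner percolation.

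For the Brownian sheet we prove that the same number is almost surely the dimension of the union of all contours at a fixed level, and that it is attained by a single contour. The exponent comes from an explicit distribution associated with four independent Brownian paths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ke} Kendall showed that the level set of the Brownian sheet through a fixed point is almost surely totally disconnected at that point. Nevertheless level sets separate the plane, so they have components larger than a point. We call these components \emph{contours}. The whole level set has Hausdorff dimension $3/2$, see \cite{Ad}, and it is a basic problem to find the dimension of its contours.

Near a point the Brownian sheet resembles additive Brownian motion, the sum of two independent Brownian motions, one in each coordinate. Dalang and Walsh \cite{DW} used this to study \emph{bubbles}, the components of the complement of a level set. Dalang and Mountford proved that Jordan arcs in a level set of the sheet are nowhere differentiable \cite{DM96}, and they constructed Jordan curves in the level sets of additive Brownian motion \cite{DM01}. Following the estimates of \cite{Mo}, they showed in \cite{DM17} that for both fields the boundary of a bubble has dimension
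$\frac14\big(1+\sqrt{13+4\sqrt5}\big)\approx1.421$.
This boundary is disconnected, and their result does not give the dimension of a contour.

The closest earlier work concerns a lattice model. The cycles of T\'oth's corner percolation are the level lines of a sum of two simple random walks. Pete \cite{Pe} proved that the expected length of a typical cycle of diameter $n$ grows with exponent
\begin{equation}\label{eqD}
D=\frac{1+\sqrt{17}}4 .
\end{equation}
This leads to the prediction that the Dalang--Mountford curves have Hausdorff dimension $D$. An expected length on the lattice gives no almost sure lower bound for a Hausdorff dimension, and the sheet lacks the product structure of the lattice model. We prove the prediction, and we show that $D$ is also the largest dimension of a contour of the Brownian sheet.

In Section \ref{secprel} we fix the notation and attach four independent Brownian paths to each point of the plane.

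In Section \ref{secsep} we find the exact law of the size of the smallest interval which separates two of these paths from the other two. The argument is a continuous counterpart of the recursion in \cite{Pe}. When there is no such interval, the algorithm of \cite{DW} gives two curves, one above and one below the given level.

In Section \ref{seclow} we construct a measure on the points where two such curves meet. This gives a contour of dimension at least $D$. In Section \ref{secup} we prove the matching upper estimate, and Corollary \ref{corsheet} contains our result for the Brownian sheet.

In Section \ref{secadd} we return to additive Brownian motion. Theorem \ref{thadd} says that \emph{every} nondegenerate continuum in its level set has dimension $D$. For the sheet we do not prove this last, stronger statement.

\section{Preliminaries}\label{secprel}

Let $W$ be white noise on $[0,\infty)^2$. The Brownian sheet is $S(s,t)=W([0,s]\times[0,t])$. Additive Brownian motion is $A(s,t)=B_1(s)+B_2(t)$, where $B_1,B_2$ are independent standard Brownian motions. A \emph{contour at level $u$} of a function $f$ is a component of $\{x\in(0,\infty)^2:f(x)=u\}$ with more than one point. A \emph{continuum} is a compact connected set with more than one point. Every point of a contour lies in a continuum contained in that contour.

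We write $|J|$ for the length of an interval. The letters $c,C$ denote positive constants which may change from line to line. Put
\[
\theta=\frac{5-\sqrt{17}}2,\qquad \theta'=\frac{5+\sqrt{17}}2 .
\]
These are the roots of $\lambda^2-5\lambda+2$. We have $0<\theta<1$ and $D=(3-\theta)/2$.

We will use the energy criterion \cite[Chapter 4]{Fa}: if $\nu$ is a finite measure and
\[
I_\beta(\nu)=\iint|x-y|^{-\beta}\,d\nu(x)\,d\nu(y)<\infty,
\]
then every set of positive $\nu$-measure has Hausdorff dimension at least $\beta$. We will also use boundary bumping: the closure of a component of a proper open subset of a continuum meets the complement of that subset.

\begin{lemma}\label{lemuni}
Let $f$ be continuous on a closed rectangle $Q$, and let $U^\pm$ be components of $\{y\in Q:\pm f(y)>0\}$. Then $\overline{U^+}\cap\overline{U^-}$ is contained in one component of $\{f=0\}$.
\end{lemma}

\begin{proof}
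Let $U$ be the component of $Q\setminus\overline{U^+}$ containing $U^-$. The closed sets $\overline U$ and $Q\setminus U$ are connected and cover $Q$. Since $Q$ is unicoherent, their intersection is connected. It contains $\overline{U^+}\cap\overline{U^-}$ and lies in the relative boundary of $U^+$, where $f=0$.
\end{proof}

We treat the two fields together. On $[1,\infty)^2$ each has the law of
\begin{equation}\label{eqmodel}
X(s,t)=\xi+W\big(([0,s]\times[0,t])\cap\Omega\big),
\end{equation}
where $\xi$ is a nondegenerate Gaussian variable independent of $W$. For the sheet $\Omega=[0,\infty)^2\setminus[0,1]^2$. For additive Brownian motion $\Omega$ is the union of $[0,1]\times(1,\infty)$ and $(1,\infty)\times[0,1]$. We allow $\xi$ to have any mean and any positive variance.

Suppose $x=(s,t)\in[3,M]^2$. For $0\le a\le1$ put
\begin{equation}\label{eqpaths}
\begin{split}
B_x^\pm(a)&=\pm W\big(\Omega\cap\{(s\pm\alpha,\tau):0\le\alpha\le a,\ \tau\le t-\alpha\}\big),\\
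V_x^\pm(a)&=\mp W\big(\Omega\cap\{(\sigma,t\pm\alpha):0\le\alpha\le a,\ \sigma\le s-\alpha\}\big).
\end{split}
\end{equation}
The four regions overlap only in null sets. Hence these are independent Brownian motions, run with deterministic clocks whose speeds lie in $[1,M]$. When convenient we continue them independently after time $1$.

For any four paths $B^\pm,V^\pm$ starting from $0$ we write $B(\pm a)=B^\pm(a)$ and $V(\pm a)=V^\pm(a)$, $a\ge0$.

\begin{lemma}\label{lemerr}
Almost surely there is $C_0<\infty$ such that for all $x\in[3,M]^2$ and $a,b\in[-1,1]$
\[
\big|X(x+(a,b))-X(x)-B_x(a)+V_x(b)\big|\le C_0\max(|a|,|b|)^{0.9}.
\]
\end{lemma}

\begin{proof}
In the additive case the left side is zero. For the sheet it is a signed sum of boundedly many terms $W(T)$. Here $T$ is an axis-parallel rectangle, or an isosceles right triangle with axis-parallel legs, of diameter at most $C\max(|a|,|b|)$.

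Consider all such $T\subset[2,M+1]^2$ of diameter at most $2^{-n}$. The variables $W(T)$ have variance at most $4^{-n}$, and their $\varepsilon$-covering numbers in $L^2$ are at most $C\varepsilon^{-C}$. By Dudley's bound and Borell's inequality \cite{AT}, the probability that $\sup|W(T)|>Cn2^{-n}$ is summable in $n$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Separating intervals for four Brownian paths}\label{secsep}

\begin{definition}
Consider four continuous paths $B^+,B^-,V^+,V^-$ starting in the interior of a compact interval $J$. Stop each when it first hits an endpoint of $J$. We say that $J$ is \emph{separating} if $B^+,B^-$ stop at one endpoint and $V^+,V^-$ stop at the other. We say that $J$ is \emph{balanced} if $B^+,B^-$ stop at different endpoints, and so do $V^+,V^-$.
\end{definition}

If the paths start from $0$, let $Q(J)$ be the rectangle around the origin whose four sides are given by the four stopping times. If $J$ is separating, then $B(s)-V(t)$ does not vanish on $\partial Q(J)$. If $J$ is balanced, then $Q(J)$ has two opposite corners $c^\pm(J)$ at which $B(s)-V(t)=\pm|J|$.

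\begin{lemma}\label{lemint}
The intersection of two separating intervals is separating.
\end{lemma}

\begin{proof}
We may assume that the intervals are $[a,b]$ and $[a',b']$ with $a<a'<b<b'$. The two paths which leave $[a,b]$ at $a$ leave both $[a',b]$ and $[a',b']$ at $a'$. Hence the other two leave $[a',b']$ at $b'$, and so they leave $[a',b]$ at $b$.
\end{proof}

Now let the four paths be independent standard Brownian motions, each started from $1$ or $-1$. There are sixteen starting configurations. A configuration is balanced if $B^+(0)\ne B^-(0)$ and $V^+(0)\ne V^-(0)$.

Consider the separating intervals which have endpoints in $2^{-n}\Z$ and contain $[-1,1]$ in their interior. If there is one, then by Lemma \ref{lemint} there is a smallest one, $I_n$. Otherwise put $I_n=\R$. The intervals $I_n$ decrease. Set
\[
I_*=\bigcap_nI_n,\qquad R=|I_*|/2\in[1,\infty].
\]

\begin{theorem}\label{thlaw}
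For every starting configuration, $R$ is almost surely finite and $\EE R^\lambda<\infty$ for all $\lambda<\theta$. For a balanced configuration,
\begin{equation}\label{eqlaw}
\EE R^\lambda=\frac2{\lambda^2-5\lambda+2}\qquad(\lambda<\theta),
\end{equation}
and for $r>1$, writing $J_a=[a,a+2r]$,
\begin{equation}\label{eqF}
F(r):=\frac1{2r}\int_{1-2r}^{-1}\PP(J_a\text{ is balanced},\ I_*\not\subset J_a)\,da
=\frac{r^{-\theta}-r^{-\theta'}}{\sqrt{17}} .
\end{equation}
\end{theorem}

Thus for a balanced start $\log R$ is distributed as the sum of two independent exponential variables with rates $\theta$ and $\theta'$.

\begin{proof}
Let $I\subset J$ be intervals. Let $q<p$ be the images of the endpoints of $I$ under the increasing affine map of $J$ onto $[0,1]$. Put
\[
k(I,J)=p^2(1-q)^2+q^2(1-p)^2,\qquad \ell(I,J)=2p(1-p)q(1-q).
\]
Suppose $B^\pm$ start at one endpoint of $I$ and $V^\pm$ at the other. By the gambler's ruin formula, $J$ is separating with probability $k$ and balanced with probability $2\ell$. From a balanced configuration on the endpoints of $I$, these probabilities are $\ell$ and $k+\ell$.

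We average over the position of $J$. With $t=|I|/|J|$ and $p=q+t$, direct integration gives
\begin{equation}\label{eqKL}
\begin{split}
K(t)&:=\int_0^{1-t}k\,dq=\frac{1+10t^2-10t^3-t^5}{15},\\
L(t)&:=\int_0^{1-t}\ell\,dq=\frac{1-5t^2+5t^3-t^5}{15}.
\end{split}
\end{equation}
For an arbitrary starting configuration $\sigma$, the same integral of the probability that $J$ is separating is a polynomial $K_\sigma(t)$ with $K_\sigma(0)=1/15$. If $\sigma$ is balanced, then $K_\sigma=L$.

Fix $J$ containing $[-1,1]$ in its interior. The event $\{I_n=I\}$ is determined by the paths stopped on $\partial I$. Applying the strong Markov property to each path and summing over $I\subset J$, we get
\[
\PP(I_n\subset J,\ J\text{ is separating})=\EE\big[k(I_n,J);\,I_n\subset J\big].
\]
The same identity holds with ``balanced'' and $2\ell$ in place of ``separating'' and $k$. Unless an endpoint of $J$ is an atom of the law of an endpoint of $I_*$, we may let $n\to\infty$ and replace $I_n$ by $I_*$.

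Brownian motion crosses a fixed level immediately after hitting it. So if $J$ is separating, then almost surely all sufficiently close intervals are separating, and $I_*\subset J$. Integrating over the position of $J$, with $|J|=2r$, we obtain
\begin{equation}\label{eqren}
K_\sigma(1/r)=\EE\big[K(R/r);\,R\le r\big].
\end{equation}
For a balanced start the second identity gives
\begin{equation}\label{eqren2}
F(r)=K(1/r)+L(1/r)-2\,\EE\big[L(R/r);\,R\le r\big].
\end{equation}

For a polynomial $P(t)=\sum c_jt^j$ and $\lambda<0$ put
\[
\widehat P(\lambda)=\int_0^1P(t)t^{-\lambda-1}dt=\sum_j\frac{c_j}{j-\lambda}.
\]
Let $w=\lambda(5-\lambda)$. Since $(2-\lambda)(3-\lambda)=6-w$, formula \eqref{eqKL} gives
\[
\widehat K=\frac{w-2}{w(6-w)},\qquad \widehat L=\frac{-2}{w(6-w)} .
\]
Multiply \eqref{eqren} by $r^{\lambda-1}$ and integrate over $r>1$. We find
\[
\EE R^\lambda=\widehat K_\sigma(\lambda)/\widehat K(\lambda)\qquad(\lambda<0).
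\]
The right side is a rational function with no pole in $(-\infty,\theta)$, and it tends to $1$ as $\lambda\to0$. Hence $R<\infty$ almost surely. By Landau's theorem, the Laplace transform of a positive measure on $[0,\infty)$ is singular at its abscissa of convergence \cite[Chapter II]{Wi}. Therefore the identity extends to all $\lambda<\theta$. For a balanced start its right side is $2/(2-w)$, which is \eqref{eqlaw}.

In the same way \eqref{eqren2} gives, for $\lambda<0$,
\[
\int_1^\infty F(r)r^{\lambda-1}dr=\widehat K+\widehat L-\frac{4\widehat L}{2-w}=\frac1{2-w}
=\frac1{\sqrt{17}}\Big(\frac1{\theta-\lambda}-\frac1{\theta'-\lambda}\Big).
\]
As $L(1)=0$, the function $F$ is continuous by \eqref{eqren2}. Uniqueness of the Laplace transform proves \eqref{eqF}.
\end{proof}

Now let the four Brownian motions start from $0$. Let $J'$ be an interval containing $0$ in its interior, and let $J$ contain $J'$ in its interior. The four pieces of path between the exits from $J'$ and from $J$ form the \emph{passage} from $J'$ to $J$. Mapping $J'$ affinely onto $[-1,1]$, we define $I_*$ as above from the paths after their exits from $J'$.

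Assume that $J'$ is balanced. We call the passage \emph{open} if $J$ is balanced and $I_*\not\subset J$.

\begin{lemma}\label{lemarms}
Almost surely on the event that the passage is open, there is $\eta>0$ with the following property. For each sign, $c^\pm(J')$ is joined to $c^\pm(J)$ by an axis-parallel polygonal path in $Q(J)$ on which $\pm(B(s)-V(t))\ge\eta|J|$. The number $\eta$ can be chosen as a measurable function of the passage alone.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat the positive sign. We use the algorithm of Dalang and Walsh inside $Q(J)$, starting from $c^+(J')$. From $(s,t)$ we move horizontally to a maximum point of $B$ on the component of $\{B>V(t)\}$ containing $s$. From the new point $(s,t)$ we move vertically to a minimum point of $V$ on the component of $\{V<B(s)\}$ containing $t$. Then we repeat.

The successive values $b_n$ of $B$ increase to some $b$, and the values $a_n$ of $V$ decrease to some $a$. After the first two moves, $[a_n,b_n]$ almost surely contains $J'$ in its interior. From then on the components used by the algorithm contain $0$.

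Suppose that $[a,b]$ lies in the interior of $J$. Then $B^\pm$ hit $a$ before exceeding $b$, and $V^\pm$ hit $b$ before going below $a$. Let $b'\le b$ be the largest value taken by $B^\pm$ before they hit $a$. Let $a'\ge a$ be the smallest value taken by $V^\pm$ before they hit $b'$. The interval $[a',b']$ contains $J'$ in its interior.

The number $b'$ is a local maximum value of one of $B^\pm$, and $a'$ is a local minimum value of one of $V^\pm$. Independent Brownian motions almost surely have no common local extreme value. Thus $B^\pm$ go below $a'$ immediately after first hitting it, and $V^\pm$ go above $b'$ immediately after first hitting it. Consequently $[a'-\varepsilon,b'+\varepsilon']$ is separating for all small $\varepsilon,\varepsilon'>0$. This gives $I_*\subset J$, a contradiction.

So we may assume that $b=\max J$, the case $a=\min J$ being symmetric. One of $V^\pm$ reaches $\min J$ while staying a positive distance below $\max J$. Hence $a_n=\min J$ for some finite $n$. The next horizontal move ends at $c^+(J)$.

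We have obtained a finite polygonal path on which $B(s)-V(t)$ has a positive minimum. Each of its segments either avoids the open time interval between the two corresponding exits from $J'$, or crosses all of it. The range of $B$, or of $V$, over the closure of this time interval is exactly $J'$. Hence the minimum depends only on the passage.
\end{proof}

\section{Lower estimate for the largest contours}\label{seclow}

In this section $X$ is either of the fields \eqref{eqmodel}, $u\in\R$ is fixed, and $M=4$. We look for points at which infinitely many consecutive passages carry the two paths of Lemma \ref{lemarms}.

Let $m\ge2$ be an integer. By \eqref{eqF} there is a pair $J'\subset\operatorname{int}J$ with $|J|=m|J'|$ for which the passage from a balanced configuration is open with probability at least $F(m)$. Hence we can choose $\eta_m\in(0,1)$ and an event, determined by the passage and of probability exactly
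\[
p_m=F(m)/2=m^{-\theta+o(1)},
\]
on which the following hold:
\begin{itemize}
\item $J$ is balanced and the conclusion of Lemma \ref{lemarms} holds with $\eta=\eta_m$;
\item each of the four pieces has duration between $\eta_m|J|^2$ and $|J|^2/\eta_m$.
\end{itemize}
We also take $\eta_m$ so small that $\operatorname{dist}(J',\partial J)\ge\eta_m|J|$. On this event we call the passage \emph{good of type $m$}. By Brownian scaling and relabelling, the definition applies to every increasing affine image of $(J',J)$ and to every balanced starting configuration. For the paths \eqref{eqpaths}, durations are measured in their Brownian clocks.

Choose $m_k\to\infty$ so slowly that $\log m_k+\log(1/\eta_{m_k})=o(k)$. Take intervals $J_0\supset J_1\supset\cdots$ such that $(J_{k+1},J_k)$ is an increasing affine image of the pair of type $m_k$. Translate them so that their common point is $0$. Put
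\[
h_k=|J_k|,\qquad \tau_k^-=\frac{\eta_{m_k}h_k^2}4,\qquad
\tau_k^+=h_k^2+\sum_{l\ge k}\frac{h_l^2}{\eta_{m_l}},\qquad P_k=\prod_{l<k}p_{m_l}.
\]
We take $h_0$ so small that $\tau_0^+\le1/2$. As $k\to\infty$,
\begin{equation}\label{eqscales}
h_{k+1}=h_k^{1+o(1)},\quad \eta_{m_k}=h_k^{o(1)},\quad \tau_k^\pm=h_k^{2+o(1)},\quad P_k=h_k^{\theta+o(1)}.
\end{equation}

Let $Q_0\subset[3,4]^2$ be a closed square of side $\tau_0^-/2$. For $x\in Q_0$ and $0\le i\le n$, let $G_{i,n}(x)$ be the following event for the paths \eqref{eqpaths}:
\begin{itemize}
\item $J_n$ is balanced, and all four paths leave it by Brownian time $h_n^2$;
\item the passage from $J_{k+1}$ to $J_k$ is good for every $i\le k<n$.
\end{itemize}
The first condition has a probability $q_n$ which does not depend on $x$, and $q_n\ge c\eta_{m_n}^4=h_n^{o(1)}$. By the strong Markov property,
\begin{equation}\label{eqG}
\PP(G_{i,n}(x))=q_nP_n/P_i .
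\end{equation}
On this event, for $i\le k<n$, the exit times from $J_k$ in the parameter $a$ of \eqref{eqpaths} lie in $[\tau_k^-,\tau_k^+]$. The upper bound also holds for $k=n$. Put
\[
E_n(x)=G_{0,n}(x)\cap\{|X(x)-u|\le h_n\},\qquad \pi_n=h_nq_nP_n=h_n^{1+\theta+o(1)}.
\]

\begin{lemma}\label{lemmom}
For $x\in Q_0$ and $n\ge1$ we have $c\pi_n\le\PP(E_n(x))\le C\pi_n$. Let $x=(s,t)$ and $x'=(s',t')$ belong to $Q_0$, and let $0<d_0\le d_1$ be the numbers $|s-s'|,|t-t'|$ in increasing order. Then for every $\varepsilon>0$
\begin{equation}\label{eqtwo}
\PP(E_n(x)\cap E_n(x'))\le C_\varepsilon\,\pi_n^2\,d_1^{-(1-\theta)/2-\varepsilon}\,d_0^{-\theta-\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
We have $X(x)=-B_x^-(1)+V_x^-(1)+\xi_x$. Here $\xi_x$ is Gaussian and independent of the four paths, and its variance is bounded above and below. Given $G_{0,n}(x)$, the variables $B_x^-(1)$ and $V_x^-(1)$ have bounded second moments, by the strong Markov property at the exits from $J_0$. Hence the conditional density of $X(x)$ is bounded above and below on $[u-1,u+1]$. This proves the first statement.

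If $d_1\le h_n^2$, then \eqref{eqtwo} follows from the first statement, because
$\pi_n^{-1}\le C_\varepsilon d_1^{-(1+\theta)/2-\varepsilon}$.
So assume that $d_1>h_n^2$. We use the small scales at both points and the large scales at $x$ only.

First consider the small scales. Put $d=d_0/3$. Let $i\le n$ be the least index with $\tau_i^+\le d$. Let $H(x)$ be the intersection of $G_{i,n}(x)$ with the event that the four paths at $x$ are bounded by $1$ in absolute value on $[0,d]$. If there is no such $i$, let $H(x)$ be the sure event. Since $d\le\tau_0^-$, the event $G_{0,n}(x)$ implies $H(x)$. The event $H(x)$ depends only on the paths on $[0,d]$. By \eqref{eqscales} and \eqref{eqG}, in both cases
\begin{equation}\label{eqH}
\PP(H(x))\le C_\varepsilon\,q_nP_n\,d_0^{-(\theta+\varepsilon)/2}.
\end{equation}
We claim that
\begin{equation}\label{eqdec}
\PP(H(x)\cap H(x'))\le C\,\PP(H(x))\,\PP(H(x')).
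\end{equation}
We may assume that $i$ exists. The two events depend on disjoint parts of the noise unless $X$ is the sheet and $(s-s')(t-t')<0$. In that case assume $s<s'$ and $t>t'$. The only overlap is between the regions defining $B_x$ and $V_{x'}$, and it is the square
\[
O=[s-d,s+d]\times[t'-d,t'+d].
\]
Put $\zeta=W(O)/(2d)$, a standard Gaussian variable. The integral over $O$ of a function of the first coordinate times a function of the second factorizes. Therefore
\[
\EE[B_x(a)V_{x'}(b)]=\EE[B_x(a)\zeta]\,\EE[V_{x'}(b)\zeta]\qquad(|a|,|b|\le d),
\]
and $H(x),H(x')$ are conditionally independent given $\zeta$.

Given the four paths at $x$ on $[0,d]$, the variable $\zeta$ is Gaussian with variance $v\in[1/2,1]$ and mean
\[
N=\int_{-d}^d\frac{dB_x(a)}{t-|a|}.
\]
Integration by parts shows that $|N|\le C$ on $H(x)$. The ratio of the conditional density of $\zeta$ at $z$ to its unconditional density is
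\[
v^{-1/2}\exp\Big(\frac{z^2}2-\frac{(z-N)^2}{2v}\Big)\le\sqrt2\,e^{zN}.
\]
By Bayes' formula, $\PP(H(x)\mid\zeta)\le\sqrt2\,e^{C|\zeta|}\PP(H(x))$. The same holds at $x'$. Multiplying the two bounds and taking expectations proves \eqref{eqdec}.

Next we take the levels into account. The event $E_n(x)\cap E_n(x')$ implies
\[
Z=\{|X(x')-X(x)|\le2h_n\}.
\]
Suppose that $d_1=|s-s'|$, the other case being symmetric. Let $T$ be the product of the middle third of the interval between $s$ and $s'$ with $[0,1]$. Then $X(x')-X(x)$ contains the summand $\pm W(T)$. This has variance $d_1/3$, and it is independent of the remaining summand together with $H(x)$ and $H(x')$. Hence
\begin{equation}\label{eqZ}
\PP(H(x)\cap H(x')\cap Z)\le Ch_nd_1^{-1/2}\,\PP(H(x)\cap H(x')).
\end{equation}

Finally consider the large scales. Let $\mathcal C$ be generated by the noise in the cross
\[
\{(\sigma,\tau):|\sigma-s|\le2d_1\text{ or }|\tau-t|\le2d_1\}.
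\]
The events $H(x),H(x'),Z$ and the four paths at $x$ up to time $2d_1$ are $\mathcal C$-measurable. By \eqref{eqpaths}, the later increments of these paths are independent of $\mathcal C$.

Let $j<n$ be the largest index with $\tau_j^-\ge2d_1$. It exists by the choice of $Q_0$. On $G_{0,n}(x)$ the exits from $J_j$ occur no earlier than $2d_1$, the interval $J_j$ is balanced, and the last $j$ passages are good. The strong Markov property, \eqref{eqscales} and the assumption $d_1>h_n^2$ give
\begin{equation}\label{eqout}
\PP(G_{0,n}(x)\mid\mathcal C)\le P_j\le C_\varepsilon d_1^{\theta/2-\varepsilon}.
\end{equation}
Given $W$, the event $|X(x)-u|\le h_n$ has probability at most $Ch_n$, because of the summand $\xi$. Combining this with \eqref{eqH}--\eqref{eqout} proves \eqref{eqtwo}.
\end{proof}

\begin{lemma}\label{lemlow}
With positive probability there is a rectangle $Q\subset[2,5]^2$, with rational vertices and opposite corners $c^+,c^-$, having the following property. The corner $c^\pm$ belongs to a component $U^\pm$ of $\{y\in Q:\pm(X(y)-u)>0\}$, and
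\[
\dim_H\big(\overline{U^+}\cap\overline{U^-}\big)\ge D .
\]
\end{lemma}

\begin{proof}
Define random measures on $Q_0$ by $d\nu_n=\pi_n^{-1}\mathbf 1_{E_n(x)}\,dx$. By Lemma \ref{lemmom}, $\EE\nu_n(Q_0)\ge c$. Let $0\le\beta<D$ and take $\varepsilon$ small. Since $\theta<1$, we can integrate \eqref{eqtwo} first over $d_0\in(0,d_1)$ and obtain
\[
\sup_n\EE I_\beta(\nu_n)\le C_\varepsilon\int_0^1 d_1^{(1-\theta)/2-\beta-2\varepsilon}\,dd_1<\infty .
\]
For $\beta=0$ this bounds the second moment of the total mass. By the Paley--Zygmund inequality, $\PP(\nu_n(Q_0)\ge c)\ge c$.

Choose $0=\beta_0<\beta_1<\cdots$ tending to $D$. By Markov's inequality there are constants $C_l$ such that the events
\[
\{\nu_n(Q_0)\ge c,\ \ I_{\beta_l}(\nu_n)\le C_l\text{ for all }l\}
\]
have probabilities bounded below. With positive probability infinitely many of them occur. In that case a subsequence of $\nu_n$ converges weakly to a nonzero measure $\nu$. By lower semicontinuity, $I_\beta(\nu)<\infty$ for all $\beta<D$.

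Suppose that $E_n(x)$ holds. Translate by $x$ the two polygonal paths of the passage from $J_{k+1}$ to $J_k$. They lie within distance $2\tau_k^+=h_k^{2+o(1)}$ of $x$. On them $\pm(B_x-V_x)\ge h_k^{1+o(1)}$, while the error in Lemma \ref{lemerr} is at most $C_0h_k^{1.8+o(1)}$. Hence there is a random $k_0$, independent of $x$ and $n$, such that on these paths
\begin{equation}\label{eqmargin}
\pm(X(y)-X(x))\ge|y-x|^{2/3}\qquad\text{whenever }k_0\le k<n .
\end{equation}
For each sign the paths fit together. They join a point within distance $2\tau_n^+$ of $x$ to the corner $x+c^\pm(J_{k_0})$, inside the rectangle $x+Q(J_{k_0})$. The distances from $x$ to the sides of this rectangle lie in $[\tau_{k_0}^-,1/2]$.

Every $x\in\operatorname{supp}\nu$ is a limit of points $x_n$ for which $E_n(x_n)$ holds, along a subsequence. In particular $X(x)=u$. Passing to Hausdorff limits, we obtain a rectangle around $x$ and continua $\gamma^\pm$ in it which join $x$ to two opposite corners and satisfy \eqref{eqmargin}. By boundary bumping, $x$ is in the closure of the component of $\gamma^\pm\setminus\{x\}$ which contains the corner. On this component $\pm(X-u)>0$.

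Enlarging the rectangle slightly, we find a rational rectangle $Q$ with corners $c^\pm$ such that $x\in\overline{U^+}\cap\overline{U^-}$. There are countably many choices of $Q$ and $c^\pm$. For one of them $\overline{U^+}\cap\overline{U^-}$ has positive $\nu$-measure, and the energy criterion applies.
\end{proof}

\begin{theorem}\label{thlow}
For every $u\in\R$, almost surely the Brownian sheet has a contour at level $u$ of Hausdorff dimension at least $D$.
\end{theorem}

\begin{proof}
Consider \eqref{eqmodel} in the case of the sheet, with $\xi$ of mean $z$ and variance $3/4$. Let $p(z)$ be the probability of the event in Lemma \ref{lemlow} for the level $0$. The function $p$ is positive. It is continuous, being the convolution of a bounded function with a Gaussian density.

The fields $S_n(x)=10^{-n}S(10^nx)$ are Brownian sheets. Let $A_n$ be the event of Lemma \ref{lemlow} for $S_n$ at level $10^{-n}u$. Let $\mathcal F_n$ be generated by the noise in $[0,10^n/2]^2$. Then $A_n\in\mathcal F_{n+1}$ and
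\[
\PP(A_n\mid\mathcal F_n)=p(z_n),\qquad z_n=S_n(1/2,1/2)-10^{-n}u .
\]
By Fatou's lemma, $\liminf|z_n|<\infty$ almost surely. Hence $\sum p(z_n)=\infty$. By L\'evy's conditional Borel--Cantelli lemma, almost surely some $A_n$ occurs. Lemma \ref{lemuni} gives the required contour.
\end{proof}

\section{Upper estimate for arbitrary contours}\label{secup}

\begin{theorem}\label{thup}
Let $f$ be the Brownian sheet or additive Brownian motion, and let $u\in\R$. Almost surely the union of the contours of $f$ at level $u$ has Hausdorff dimension at most $D$. Moreover, every continuum in $(0,\infty)^2\cap f^{-1}(u)$ has upper box dimension at most $D$.
\end{theorem}

\begin{proof}
Consider the field \eqref{eqmodel}. For $\delta>0$ let $Y$ be the set of points of $[3,M]^2$ which lie on a continuum in $X^{-1}(u)$ of diameter at least $\delta$. By scaling and countable unions it suffices to show that $\overline{\dim}_BY\le D$ almost surely.

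Fix $0<\lambda<\theta$. In this proof we use the intervals $J_k=[-\Lambda^{-k},\Lambda^{-k}]$, where $\Lambda$ is large. Call the passage from $J_{k+1}$ to $J_k$ \emph{closing} if there is a separating interval $I$, with $J_{k+1}\subset I\subset J_k$, such that:
\begin{itemize}
\item the endpoints of $I$ are at distance at least $\eta\Lambda^{-k}$ from $J_{k+1}$;
\item until it leaves $I$, each path stays at distance at least $\eta\Lambda^{-k}$ from the endpoint which it does not hit.
\end{itemize}
This event depends only on the passage, and it implies
\begin{equation}\label{eqtrap}
|B(s)-V(t)|\ge\eta\Lambda^{-k}\quad\text{on }\partial Q(I).
\end{equation}
For each of the sixteen starting configurations, the limit as $\eta\to0$ of the probability that the passage is not closing is at most $\PP(R\ge\Lambda/2)$. Apply Theorem \ref{thlaw} with an exponent between $\lambda$ and $\theta$. We can then fix $\Lambda$, and after it $\eta$, so that all sixteen probabilities are at most $\Lambda^{-\lambda}$.

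Fix a small $\varepsilon>0$. Cover $[3,M]^2$ by at most $C\Lambda^{4n}$ squares of side $\Lambda^{-2n}$ with centres in $[3,M]^2$. Call a centre $x$ \emph{exposed} if $|X(x)-u|\le n\Lambda^{-n}$ and no passage at $x$ with $\varepsilon n\le k\le(1-\varepsilon)n$ is closing. By the strong Markov property and the independence of $\xi$,
\[
\PP(x\text{ is exposed})\le Cn\Lambda^{-n}\Lambda^{-\lambda(1-2\varepsilon)n}.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely for all large $n$ there are at most
\begin{equation}\label{eqcount}
\Lambda^{(3-\lambda(1-2\varepsilon)+\varepsilon)n}
\end{equation}
exposed centres.

We claim that almost surely, for large $n$, every square meeting $Y$ has an exposed centre. The bound on $|X(x)-u|$ follows from the usual modulus of continuity $C\sqrt{r\log(1/r)}$ of $X$.

For a given centre and a given $k$ in the above range, the exit times from $J_{k+1}$ and $J_k$ lie in $[n^{-2}\Lambda^{-2k},n^2\Lambda^{-2k}]$, except with probability at most $Ce^{-cn^2}$. So for large $n$ this holds for all centres and all such $k$.

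Suppose that one of these passages at $x$ is closing, with interval $I$. For large $n$ the rectangle $x+Q(I)$ contains the square centred at $x$, and its diameter is less than $\delta$. By \eqref{eqtrap} and Lemma \ref{lemerr}, on its boundary
\[
|X-u|\ge\eta\Lambda^{-k}-C_0\big(n^2\Lambda^{-2k}\big)^{0.9}-n\Lambda^{-n}>0 .
\]
Hence the square does not meet $Y$, and the claim follows.

By \eqref{eqcount}, $\overline{\dim}_BY\le(3-\lambda(1-2\varepsilon)+\varepsilon)/2$. Letting $\varepsilon\to0$ and $\lambda\to\theta$ along sequences finishes the proof.
\end{proof}

Theorems \ref{thlow} and \ref{thup} together give our result for the sheet.

\begin{corollary}\label{corsheet}
Let $u\in\R$. Almost surely the union of all contours of the Brownian sheet at level $u$ has Hausdorff dimension $(1+\sqrt{17})/4$, and some single contour has this dimension.
\end{corollary}

\section{Every contour of additive Brownian motion}\label{secadd}

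For additive Brownian motion there is a countable set of points which meets every continuum in the level set. Near these points the two coordinate processes behave like three-dimensional Bessel processes, so a zero--one law is available.

\begin{lemma}\label{lembes}
Let $\rho_1,\rho_2$ be independent three-dimensional Bessel processes started from $0$. Almost surely every continuum in $\{(s,t):\rho_1(s)=\rho_2(t)\}$ which contains the origin has Hausdorff dimension at least $D$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemlow} in the additive case. By countability we can fix a rectangle $Q=[s_1,s_2]\times[t_1,t_2]$ and corners $c^\pm$ for which its conclusion has positive probability.

Let $\mathbf m$ be the $\sigma$-finite law of two independent Brownian paths, $B$ on $[s_1,s_2]$ and $V$ on $[t_1,t_2]$, whose initial values have Lebesgue measure as their distribution. The conclusion of Lemma \ref{lemlow}, with $B(s)-V(t)$ in place of $X-u$, holds on a set of positive $\mathbf m$-measure. The measure $\mathbf m$ is invariant under time reversal of either path, and under adding a common constant to both. So we may assume that $c^+=(s_2,t_1)$ and $c^-=(s_1,t_2)$, and that both paths are positive.

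On positive paths, $\mathbf m$ is equivalent to the law of the restrictions of $\rho_1,\rho_2$ to the two intervals. Hence the conclusion holds with positive probability for $g(s,t)=\rho_1(s)-\rho_2(t)$.

On this event $\rho_2(t_1)<\rho_1(s_2)$ and $\rho_1(s_1)<\rho_2(t_2)$. Given the restrictions, there is therefore a positive probability that
\[
\max_{[0,t_1]}\rho_2<\rho_1(s_2)\quad\text{and}\quad\max_{[0,s_1]}\rho_1<\rho_2(t_2).
\]
Then a vertical segment in $\{g>0\}$ joins $c^+$ to the first axis, and a horizontal segment in $\{g<0\}$ joins $c^-$ to the second axis.

Let $\Gamma\subset\{g=0\}$ be a continuum containing the origin and a point outside $[0,6)^2$. Suppose that some $x\in\overline{U^+}\cap\overline{U^-}$ is not in $\Gamma$. A small disc around $x$ misses $\Gamma$ and meets both $U^+$ and $U^-$. This gives a path in $[0,6)^2\setminus\Gamma$ from the positive first axis to the positive second axis. Such a path separates the origin from the complement of $[0,6)^2$ in the quadrant, which is impossible. Thus $\Gamma\supset\overline{U^+}\cap\overline{U^-}$ and $\dim_H\Gamma\ge D$.

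The event just constructed depends only on the paths up to time $5$. By scaling, its analogues in the squares $[0,6\cdot2^{-n}]^2$ all have the same positive probability. So with positive probability infinitely many of them occur. By Blumenthal's zero--one law this probability is one. Every continuum through the origin leaves all sufficiently small squares, and the lemma follows.
\end{proof}

\begin{theorem}\label{thadd}
Let $u\in\R$. Almost surely every continuum in $(0,\infty)^2\cap A^{-1}(u)$ has Hausdorff and box dimension $(1+\sqrt{17})/4$. In particular, every contour of additive Brownian motion at level $u$ has this Hausdorff dimension.
\end{theorem}

\begin{proof}
By Theorem \ref{thup}, only the lower bound for the Hausdorff dimension remains. Put $B=B_1$ and $V=u-B_2$, so that the level set is $\{B(s)=V(t)\}$.

Fix a rational $q$. Consider a component of $\{B>q\}$ and an endpoint of it at which $B=q$. Read from this endpoint into the component, the germ of $B-q$ has a law absolutely continuous with respect to the germ of a three-dimensional Bessel process. This follows from the Bessel bridge description of Brownian excursions and, for an initial component, from Williams' time reversal theorem \cite[Chapters VII and XII]{RY}. The same holds for $V$, independently.

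The property in Lemma \ref{lembes} depends only on the germs of the two paths, since a continuum contains arbitrarily small subcontinua through each of its points. Hence almost surely it holds simultaneously for all rational $q$, all components $I$ of $\{B>q\}$ and $J$ of $\{V>q\}$, and all corners of $I\times J$ at which $B=V=q$.

Let $\Gamma$ be a continuum in the level set. The function $\varphi(s,t)=B(s)=V(t)$ is not constant on $\Gamma$, because neither path is constant on an interval. Choose a rational $q$ strictly between its minimum and maximum. Let $\Gamma_0$ be a component of $\Gamma\cap\{\varphi>q\}$. It lies in one of the products $I\times J$ above.

By boundary bumping, $\overline{\Gamma_0}$ contains a point at which $\varphi=q$. Such a point of $\overline I\times\overline J$ is a corner. Therefore $\dim_H\Gamma\ge\dim_H\overline{\Gamma_0}\ge D$.
\end{proof}

\section{Conclusions}

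Whether a point lies on a contour is governed by four independent Brownian paths. The probability that they admit no separating interval over a range of heights $r$ decays with exponent $\theta=(5-\sqrt{17})/2$. Heights scale as square roots of distances, so the dimension $3/2$ of the level set drops by $\theta/2$ to $(1+\sqrt{17})/4$.

For additive Brownian motion this is the dimension of every nondegenerate connected piece of the level set. Thus the lattice exponent of \cite{Pe} is an almost sure Hausdorff dimension in the continuum.

For the Brownian sheet it is the dimension of the union of the contours, and the largest dimension of a single contour. It is strictly smaller than the dimension of the boundary of a bubble found in \cite{DM17}. We expect that every contour of the sheet has this dimension. The argument of Section \ref{secadd} does not prove this, because it uses the exact product structure of additive Brownian motion.

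\end{document}
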